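\documentclass[11pt,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbf{F}}

\title{Small Covers and Long Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $w$ be a non-trivial element of length $n$ in a free group. We show that some subgroup of index $O(n^{6/7}\log n)$ does not contain $w$. It follows that every law of the symmetric group $S_d$ has length $\Omega\big((d/\log d)^{7/6}\big)$. We also bound the index by $O(n^{6/7}\log^4 n)$ in the fundamental group of a closed orientable surface of genus $g\ge2$. For all three statements, the best earlier bounds known to us are linear.
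\end{abstract}

\tableofcontents

\section{Introduction}

Following Hall \cite{Hall}, Stallings \cite{Sta} explained the residual finiteness of a free group $\F$ with a picture. Draw a reduced word $w$ of length $n$ as a labeled segment with $n+1$ vertices, and fill in the missing edges arbitrarily. The outcome is a covering of the bouquet in which $w$ has a lift that does not close up. So $w$ lies outside a subgroup of index at most $n+1$.

It is a long-standing problem to decide how wasteful this picture is. For a residually finite group $G$ with a fixed finite generating set, let $D_G(n)$ be the least $d$ such that every non-trivial element of length at most $n$ lies outside some subgroup of index at most $d$. Buskin \cite{Bus} proved that $D_{\F}(n)\le n/2+2$. For the surface groups
\begin{equation}\label{eq:Gamma}
\Gamma_g=\left\langle a_1,b_1,\ldots,a_g,b_g\,\middle|\,[a_1,b_1]\cdots[a_g,b_g]\right\rangle,\qquad g\ge2,
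\end{equation}
Patel \cite{Pat} gave a linear upper bound, which Bou-Rabee, Hagen and Patel \cite{BHP} extended to all virtually special groups. As far as we know, it has remained open whether $D_{\F}(n)$ or $D_{\Gamma_g}(n)$ is $o(n)$; see \cite{KT,GK} for background. We prove that both are, with a power saving.

\begin{thm}[Free groups]\label{thm:free}
There is an absolute constant $C$ such that for every free group $\F$ with a finite basis and every $n\ge2$,
\[
D_{\F}(n)\le C\,n^{6/7}\log n.
\]
\end{thm}

\begin{thm}[Surface groups]\label{thm:surface}
For every $g\ge2$ there is a constant $C_g$ such that for every $n\ge2$,
\[
D_{\Gamma_g}(n)\le C_g\,n^{6/7}\log^4 n.
\]
\end{thm}

Before describing the construction, we mention two natural sources of coverings that stop short of these bounds.

\paragraph{Congruence coverings}
Embed $\F$ in $\mathrm{SL}_2(\mathbb{Z})$ and act on a projective line modulo a prime. The entries of $w$ can be exponential in $n$, so the usual argument supplies only a prime of order $n$.

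\paragraph{Random coverings}
In a random covering of degree $d$, a lift of $w$ is likely to be embedded when $d$ is much larger than $n^2$. This is worse than drawing a segment.

\medskip

Our viewpoint is that of Stallings core graphs, which have a two-dimensional counterpart in the \emph{core surfaces} of Magee and Puder \cite{MP}. The covering space of a finitely generated subgroup consists of a compact core with trees or funnels hanging from it, and cores can be recognized by local conditions. We cut $w$ into many pieces and let them all share one random core graph. Each piece comes in through a hanging tree, crosses the core, and leaves through another hanging tree. Inside the core the pieces overlap heavily. Far enough out in the trees they have parted, and there we reconnect them. Highly periodic pieces do not part quickly, and these we wind around short cycles instead.

For surface groups, we pass to a covering of genus $O(\log n)$. It carries exponentially many core surfaces in the genus, each made of a single polygon and exhibiting the covering as a double. A shortest word cannot run around the boundary of all of them. Choosing one that it avoids gives a homomorphism to a free group which keeps the word non-trivial and lengthens it only by a logarithmic factor.

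\subsubsection*{Laws of symmetric groups}

A \emph{law} of a group is a non-trivial reduced word that is trivial under every substitution of elements of the group. A law of $S_d$ lies in every subgroup of index at most $d$ in $\F$. Thus Buskin's theorem gives the lower bound $2d-O(1)$ for its length, and Theorem \ref{thm:free} immediately gives a superlinear one.

\begin{cor}\label{cor:laws}
There is an absolute constant $c>0$ such that for $d\ge2$, every law of $S_d$, in any number of variables, has length at least $c\,(d/\log d)^{7/6}$.
\end{cor}

In the other direction, Kozma and Thom \cite{KT} found laws of length $\exp(O(\log^4d\,\log\log d))$.

\begin{rem}
The closest sublinear result we know is due to Robson \cite{Rob96}: two distinct \emph{positive} words of length $n$ are separated by permutations of $O(\sqrt n)$ points. His argument counts positions modulo a small number, which relies on the absence of inverse letters. Treating periodic and aperiodic subwords separately is a familiar device in that subject \cite{Rob89}. We also borrow the edge-by-edge exposure of random permutations from Broder and Shamir \cite{BrSh}, and the twisted retractions of a double from Baumslag \cite{Bau}.
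\end{rem}

\subsubsection*{Notation}

Subwords are always contiguous. We write $|u|$ for the length of a word or of a group element, and $u_i$ for the $i$-th letter when no list of words is involved. A \emph{leaf} of a graph is a vertex with exactly one half-edge. Implied constants are absolute; in particular, they do not depend on the rank of the free group.

\subsubsection*{Paper outline}

Section \ref{sec:graphs} sets up the graphs we build and shows how to join them. Sections \ref{sec:periodic} and \ref{sec:shared} treat periodic and aperiodic pieces, respectively, and Section \ref{sec:free} combines them to prove Theorem \ref{thm:free}. Section \ref{sec:surface} proves Theorem \ref{thm:surface}.

\section{Stallings graphs and realizations}\label{sec:graphs}

Let $X$ be a basis of $\F$. As in \cite[Section 2]{MP}, an \emph{$X$-graph} is a directed graph with edges labeled by $X$, in which the outgoing edges at each vertex have distinct labels, and so do the incoming ones. A word can be read from a given vertex in at most one way, and reduced words are read by non-backtracking paths. Attaching a hanging tree at every missing half-edge extends an $X$-graph to a covering of the bouquet. A non-backtracking path that goes out into a hanging tree moves further out at every later step.

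\begin{lem}[\cite{Hall,Sta}]\label{lem:complete}
Suppose that an $X$-graph with $d$ vertices contains a path which reads $w$ and has distinct endpoints. Then $w$ lies outside a subgroup of index at most $d$.
\end{lem}

\begin{proof}
The edges with a given label define a partial injection of the vertex set. Extend each of these to a permutation. In the resulting action of $\F$, the stabilizer of the initial vertex of the path omits $w$.
\end{proof}

\begin{defn}[Realization]
A \emph{realization} of a list $u_1,\ldots,u_K$ of non-empty reduced words is a finite $X$-graph with paths reading $u_1,\ldots,u_K$, whose $2K$ endpoints are distinct leaves. Its \emph{size} is its number of vertices.
\end{defn}

A segment realizes a word $u$ with size $|u|+1$. A disjoint union of realizations realizes the combined list.

\begin{lem}[Joining pieces]\label{lem:join}
Let $w=w_1\cdots w_m$ be reduced, let $1=f_0<f_1<\cdots<f_K=m$, and put $u_j=w_{f_{j-1}}\cdots w_{f_j}$. If $u_1,\ldots,u_K$ has a realization of size $d$, then $w$ has one of size at most $d$.
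\end{lem}

\begin{proof}
Let $\pi_j$ be the path reading $u_j$. For $j<K$, the last edge of $\pi_j$ and the first edge of $\pi_{j+1}$ both read $w_{f_j}$. Delete these two edges and their leaves. Add one edge reading $w_{f_j}$, from the penultimate vertex of $\pi_j$ to the second vertex of $\pi_{j+1}$.

A non-backtracking path cannot pass through a leaf, and every $u_j$ has length at least two. So the deleted edges are distinct, no other step of any path uses them, and the endpoints of the new edges are not deleted. Every remaining vertex keeps the same labeled half-edges. We therefore obtain an $X$-graph, in which the paths combine to one path reading $w$ between two distinct leaves.
\end{proof}

The places where we cut are determined by the following notion. From here until the end of Section \ref{sec:free}, $R\ge2$ is an integer.

\begin{defn}[Repetitive words, free positions]
A word $u$ has \emph{period} $p$, where $1\le p\le|u|$, if $u_i=u_{i+p}$ for all $i\le|u|-p$. It is \emph{repetitive} if it has a period $p\le|u|/R$. A position in a word is \emph{free} if no occurrence of a repetitive subword covers it.
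\end{defn}

We will use the following observation. If $u$ occurs in some word at two places that are $\Delta$ apart, with $0<\Delta\le|u|$, then $u$ has period $\Delta$. Hence
\begin{equation}\label{eq:spacing}
\Delta>|u|/R\qquad\text{unless $u$ is repetitive.}
\end{equation}

\section{Periodic pieces}\label{sec:periodic}

\begin{prop}\label{prop:periodic}
Let $u$ be a reduced word of length $m\ge3$ whose free positions are exactly the first and the last. Then $u$ has a realization of size $O(1+m\log m/R)$.
\end{prop}

\begin{proof}
View $u$ as a segment in the Cayley tree of $\F$. Given a repetitive subword with period $p$ as in the definition, extend it as far as possible while keeping the period $p$, and call the result a \emph{run}. The runs cover all of $u$ except its first and last edges. Choose a minimal family $I_1,\ldots,I_s$ of runs with the same union, ordered from left to right, with periods $p_1,\ldots,p_s$. Regarded as closed intervals, consecutive runs meet and, by minimality, non-consecutive ones do not. Therefore
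\begin{equation}\label{eq:periods}
\sum_t p_t\le\frac1R\sum_t|I_t|\le\frac{2m}{R}.
\end{equation}

Continuing $I_t$ periodically in both directions gives a line $\Lambda_t$ in the tree. It is the axis of an element with translation length $p_t$, and $\Lambda_t\cap u=I_t$ by the maximality of a run. In particular $\Lambda_t\ne\Lambda_{t+1}$. For $1\le t<s$, let $O_t=\Lambda_t\cap\Lambda_{t+1}$. This segment has length less than $p_t+p_{t+1}$. Otherwise the two translations, suitably oriented and composed in either order, would agree on one of its vertices, so they would commute and have the same axis. Let $O_0$ be the initial vertex of $I_1$, and $O_s$ the terminal vertex of $I_s$.

The segments $O_{t-1}$ and $O_t$ lie on $\Lambda_t$. They contain, respectively, the left and right endpoints of $I_t$, and their intersections with $I_t$ are disjoint. Hence they are disjoint.

Set $p_0=p_{s+1}=0$ and $\sigma_t=p_{t-1}+p_t+p_{t+1}$. We claim that $p_t$ has a multiple $\mu_t=O(\sigma_t\log m)$ such that $O_{t-1}\cup O_t$ embeds in the cycle $C_t$ obtained from $\Lambda_t$ by identifying points $\mu_t$ apart. Let $q$ be a multiple of $p_t$ in $[2\sigma_t,3\sigma_t]$. Each of the two segments is shorter than $q$. The distances from vertices of $O_{t-1}$ to vertices of $O_t$ are at most $q$ consecutive positive integers, none exceeding $m+q$. So at most one is divisible by $q$. If there is none, take $\mu_t=q$. If there is one, write it as $Mq$ with $1\le M\le m+1$. Some positive integer $r=O(\log m)$ does not divide $M$, and $\mu_t=rq$ proves the claim.

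For $1\le t<s$, glue $C_t$ to $C_{t+1}$ along the images of $O_t$. The two distinguished segments on each cycle are disjoint, so every vertex lies on at most two cycles. At a vertex of $O_t$, the labeled half-edges are exactly those of the subgraph $\Lambda_t\cup\Lambda_{t+1}$ of the Cayley tree. Thus we have an $X$-graph.

Finally, attach the first and last edges of $u$ at the images of $O_0$ and $O_s$, each with a new leaf. These edges do not lie on $\Lambda_1$ and $\Lambda_s$, respectively, so the result is still an $X$-graph. It realizes $u$: follow $C_t$ while reading $I_t$. Its size is at most $2+\sum_t\mu_t$, and \eqref{eq:periods} gives the bound.
\end{proof}

\section{Sharing a core}\label{sec:shared}

Put $\lambda=R^2$. The main point of the next statement is that each word costs only $O(\lambda)$ vertices, although it may have length of order $R\lambda$.

\begin{prop}\label{prop:shared}
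Let $\ell$ be an integer with $5\lambda\le\ell\le R\lambda$. Let $u_1,\ldots,u_K$ be reduced words with lengths in $[\ell,2\ell]$, none of which has a repetitive prefix or a repetitive suffix. Then the list has a realization of size $O(K\lambda+\ell^2\log(2K))$.
\end{prop}

\subsection{Routes}

Set
\[
P=\max\left(\ell,\lceil K/R\rceil\right),\qquad d=16P\ell.
\]
As $\ell/R\le\lambda$, we have $d=O(\ell^2+K\lambda)$. Let $\Omega$ be the $X$-graph on $\{1,\ldots,d\}$ defined by independent, uniformly random permutations, one for each element of $X$. Fix two disjoint sets of $P$ vertices, the \emph{entrances} and the \emph{exits}. Vertices of either kind are called \emph{ports}.

\begin{defn}[Route]
A \emph{route} consists of an index $j$, a factorization $u_j=xyz$ with $\lambda<|x|,|z|\le2\lambda$, an entrance, and an exit. Its \emph{crossing word} is $y$ preceded by the last letter of $x$ and followed by the first letter of $z$. The route is \emph{open} if the path in $\Omega$ reading the crossing word from the entrance ends at the exit, repeats no vertex, and visits no other port.
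\end{defn}

There are $N=\lambda^2P^2$ routes for each index. Crossing words have length at most $2\ell$.

\begin{defn}[Twins and clashes]
Two distinct routes are \emph{twins} if they have the same entrance, exit and crossing word. Two distinct routes, with factorizations $xyz$ and $x'y'z'$, \emph{clash} if at least one of the following holds:
\begin{enumerate}
\item they have the same index;
\item they have the same entrance, and one of $x,x'$ is a suffix of the other;
\item they have the same exit, and one of $z,z'$ is a prefix of the other.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:routes realize}
Given a family of open routes, no two of which clash, the corresponding words have a realization of size at most $d+4\lambda K$.
\end{lem}

\begin{proof}
Delete the ports and their edges from $\Omega$, and attach hanging trees to what remains. There is one tree for each deleted edge joining a port to a vertex that is not a port. For each route, the path reading $y$ survives. Extend it in both directions to a path reading $xyz$. The part reading $x$ comes in through the tree determined by the entrance and the last letter of $x$, starting at depth $|x|$. The part reading $z$ similarly goes out through a tree belonging to the exit. No tree belongs to both an entrance and an exit.

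If the initial vertex of this path lies on the path of another route, the two routes have the same entrance and $x$ is a suffix of $x'$. This would be a clash. Terminal vertices are handled in the same way. So in the union of the paths all the endpoints are distinct leaves. Each path has at most $4\lambda$ vertices in the hanging trees.
\end{proof}

\subsection{Probabilities and clashes}

\begin{lem}\label{lem:prob}
\begin{enumerate}
\item Every route is open with probability at least $1/(2d)$.
\item If $\varrho$ and $\varrho'$ are distinct routes that are not twins, then
\[
\Pr\left(\varrho'\text{ is open}\mid\varrho\text{ is open}\right)\le2/d.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Reveal edges as they are needed. When a step uses an unrevealed edge, its endpoint is uniform among the vertices whose matching half-edge is unrevealed. If at most $4\ell$ edges have been revealed, there are between $d-4\ell$ and $d$ such vertices.

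The crossing word is reduced. So, until the path repeats a vertex, each step uses an unrevealed edge. A step reaches a new vertex that is not a port with probability at least
\[
1-\frac{2\ell+2P}{d}\ge1-\frac1{4\ell}.
\]
All steps before the last do so with probability at least $1/2$. The last step then reaches the specified exit with probability at least $1/d$. This proves (1).

For (2), condition on the actual path $\pi$ of the open route $\varrho$. Read the crossing word of $\varrho'$ backwards from its exit for as long as this is possible using edges of $\pi$.

Suppose first that the whole word can be read. If $\varrho'$ were open, its path would be an embedded path in $\pi$ from an entrance to an exit. It would then equal $\pi$, and the routes would be twins. So in this case $\varrho'$ is not open.

Otherwise, the reading stops at a vertex $v$, being unable to read the $i$-th letter, say. Both $v$ and $i$ are determined by $\pi$. If $\varrho'$ is open, its $i$-th edge ends at $v$ and does not lie in $\pi$. This edge also differs from the preceding edges of its own path, because that path is embedded. Thus, after the first $i-1$ steps are revealed, the next step must use an unrevealed edge and arrive at $v$. The probability of this is at most $1/(d-4\ell)\le2/d$.
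\end{proof}

\begin{lem}\label{lem:clash}
Fix a route $\varrho$ with index $j$, and an index $j'\ne j$. At most $2R\lambda P$ routes with index $j'$ clash with $\varrho$. At most $6R\lambda/\ell$ of these are twins of $\varrho$.
\end{lem}

\begin{proof}
We count clashes at the entrance. Clashes at the exit satisfy the same bounds, with suffixes in place of prefixes.

Let $xyz$ be the factorization of $\varrho$. Consider two clashing routes with index $j'$ whose first factors $x',x''$ have different lengths, and put $\Delta=\big||x'|-|x''|\big|<\lambda$. The shortest of $x,x',x''$, which we call $x_0$, is a suffix of all three. So $x_0$ occurs in $u_{j'}$ at two places $\Delta$ apart. Being a prefix of $u_j$ or of $u_{j'}$, it is not repetitive. By \eqref{eq:spacing}, $\Delta>\lambda/R$. There are therefore at most $R$ possibilities for $|x'|$. Each leaves $\lambda$ choices for $|z'|$ and $P$ choices for the exit, giving at most $R\lambda P$ routes.

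If both routes are twins of $\varrho$, their middle factors equal $y$, and we can apply the same argument to $x_0y$. This word is again a prefix of $u_j$ or $u_{j'}$, and its length is at least $\ell-2\lambda\ge\ell/2$. Hence $\Delta>\ell/(2R)$. A twin with index $j'$ is determined by $|x'|$, so there are at most $1+2R\lambda/\ell\le3R\lambda/\ell$ of them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shared}]
Let $\varepsilon=1/250$. Mark the routes independently of one another and of $\Omega$, each with probability
\[
\theta=\frac{\varepsilon d}{N}=\frac{16\varepsilon\ell}{\lambda^2P}\le1.
\]
Call a route \emph{active} if it is open and marked. Condition on a given route $\varrho$ being active. We bound the expected number of active routes that clash with it, using $\ell\le P$ and $KR\le\lambda P$.

By Lemma \ref{lem:prob}, a route that is not a twin of $\varrho$ is active with conditional probability at most $2\theta/d=2\varepsilon/N$. By Lemma \ref{lem:clash}, such routes contribute at most
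\[
\left(N+2KR\lambda P\right)\frac{2\varepsilon}{N}=2\varepsilon\left(1+\frac{2KR}{\lambda P}\right)\le6\varepsilon.
\]
A twin is active with conditional probability $\theta$. At most $\lambda$ twins have the same index as $\varrho$. So the clashing twins contribute at most
\[
\left(\lambda+\frac{6KR\lambda}{\ell}\right)\theta=16\varepsilon\left(\frac{\ell}{\lambda P}+\frac{6KR}{\lambda P}\right)\le112\varepsilon.
\]
The total is less than $1/2$. With conditional probability at least $1/2$, then, $\varrho$ clashes with no active route.

The expected number of active routes that clash with no active route is consequently at least
\[
KN\cdot\frac{\theta}{2d}\cdot\frac12=\frac{K}{1000}.
\]
Choose an outcome with at least this many. These routes have distinct indices. By Lemma \ref{lem:routes realize}, at least $K/1000$ of the words have a joint realization of size $O(\ell^2+K\lambda)$.

Repeat the construction with the remaining words, and take the disjoint union of the graphs obtained. The number of remaining words decreases geometrically, so there are $O(\log(2K))$ rounds, and the total size is $O(\ell^2\log(2K)+K\lambda)$.
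\end{proof}

\section{Free groups}\label{sec:free}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Let $w$ be a non-trivial reduced word of length at most $n$. Adjoin a new generator $s$ and put $w^+=sws^{-1}$. It suffices to find a realization of $w^+$ of size $O(n^{6/7}\log n)$. Indeed, Lemma \ref{lem:complete} then gives a subgroup $H\le\F*\langle s\rangle$ of at most that index omitting $w^+$. The subgroup $\F\cap s^{-1}Hs$ omits $w$, and its index in $\F$ is no larger.

Put
\[
m=|w^+|,\qquad R=\lceil m^{1/7}\rceil,\qquad\lambda=R^2,\qquad L=R^3.
\]
Every letter of a repetitive word occurs in it at least twice, so positions $1$ and $m$ of $w^+$ are free. Define free positions $1=f_0<\cdots<f_K=m$ as follows. Let $f_{j+1}$ be the largest free position in the open interval $(f_j,f_j+L)$ if there is one, and otherwise the first free position after $f_j$. Then $f_{j+2}\ge f_j+L$ whenever both are defined, so $K\le2m/L+2$.

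Cut $w^+$ into pieces as in Lemma \ref{lem:join}. Their total length is at most $2m$. Each begins and ends at a free position, so it has no repetitive prefix or suffix. We realize them in three groups.
\begin{itemize}
\item A piece longer than $L$ contains no other free position of $w^+$. The repetitive subwords covering its interior cannot reach its first or last position, so Proposition \ref{prop:periodic} applies. The total size for these pieces is $O(K+m\log m/R)$.
\item Of the other pieces, those shorter than $5\lambda$ are realized by segments, with total size $O(K\lambda)$.
\item Sort the rest into classes with lengths in $[\ell,2\ell)$, where $\ell=5\lambda\cdot2^i\le L$ and $i\ge0$. Applying Proposition \ref{prop:shared} to each class and summing gives total size $O(K\lambda+L^2\log m)$.
\end{itemize}
Since $K\lambda\le2m/R+2R^2$ and $L^2=R^6$, the sum is $O(m^{6/7}\log m)$. Lemma \ref{lem:join} completes the proof.
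\end{proof}

\section{Surface groups}\label{sec:surface}

The link between Theorems \ref{thm:free} and \ref{thm:surface} is the following quantitative form of residual freeness in large genus. Lengths in $\Gamma_h$ refer to the presentation \eqref{eq:Gamma}.

\begin{prop}\label{prop:to free}
Let $k\ge6$ and $h=2k$. If $1\ne\gamma\in\Gamma_h$ and $|\gamma|<2^{k-1}$, then there is a homomorphism $\rho$ from $\Gamma_h$ to a free group of finite rank such that $1\le|\rho(\gamma)|\le81k|\gamma|$.
\end{prop}

We use the terminology of \cite{MP}. The Cayley complex of $\Gamma_h$ is a plane tiled by $4h$-gons. A \emph{block} is a path reading a subword of the cyclic word $[a_1,b_1]\cdots[a_h,b_h]$, and a \emph{half-block} is a block of length $2h$. We need the following case of the description of shortest paths due to Birman and Series \cite[Theorem 2.8]{BS}; see also \cite[Sections 4 and 5.2]{MP}.

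\begin{thm}[Birman--Series]\label{thm:BS}
Let $\pi$ be a non-backtracking path in the Cayley graph of $\Gamma_h$. If neither $\pi$ nor its inverse contains a half-block, then $\pi$ is the unique shortest path between its endpoints.
\end{thm}

In particular, arcs of length less than $2h$ on the boundary of a polygon are shortest paths.

\subsection{A family of core surfaces}

Call $T\subseteq\{1,\ldots,h\}$ \emph{admissible} if it contains $h$ and exactly one element of each pair $\{2i-1,2i\}$. There are $2^{k-1}$ admissible sets. Fix one of them. The letters $a_i^{\pm1},b_i^{\pm1}$, and the edges they label, are \emph{outer} if $i\in T$ and \emph{inner} otherwise. Put
\[
c=c(T)=\prod_{i\in T}[a_i,b_i],
\]
with the factors in increasing order. This is a cyclically reduced word of length $4k$. As $T$ has no three cyclically consecutive elements, blocks in the bi-infinite words $c^{\pm\infty}$ have length at most $8$. Theorem \ref{thm:BS} gives:
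\begin{equation}\label{eq:unique}
\text{each subword of $c^{\pm\infty}$ is the only shortest word for its value in $\Gamma_h$.}
\end{equation}

Take one $4h$-gon whose boundary reads the defining relator, and glue its inner sides in pairs. The result $Y$ is a compact surface of genus $k$ with one boundary component. Its $1$-skeleton consists of the boundary cycle, which reads $c$ from a base vertex $v_0$, and one loop for each inner generator. All its vertices lie on the boundary. The bound on blocks shows that $Y$ is strongly boundary reduced with a shortest boundary cycle. So it is a core surface \cite[Propositions 4.3 and 5.9]{MP}, namely that of the subgroup $B=\pi_1(Y,v_0)$ of $\Gamma_h$.

Let $\epsilon$ be the last edge of the boundary cycle. The other boundary edges form a spanning tree of $Y^{(1)}$. For a vertex $v$, let $c_v$ be the proper prefix of $c$ leading from $v_0$ to $v$. If the inner generator $z$ labels a loop at $v$, set $z'=c_vzc_v^{-1}$. The defining relator of $\Gamma_h$ is then freely equal to $c'c$, where
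\[
c'=\prod_{i\notin T}[a_i',b_i'].
\]
It follows that $B$ is free on the elements $z'$, and that $c=c'^{-1}$ in $B$. Moreover, $\Gamma_h$ is generated by the outer generators and the $z'$, subject only to $c'c=1$.

The next lemma shows that winding around the boundary of $Y$, measured in the free basis of $B$, is visible in a shortest word of $\Gamma_h$.

\begin{lem}\label{lem:winding}
Let $y$ be a shortest word in $\Gamma_h$ that labels a path in $Y$ from $v$ to $v'$. Suppose that $y$ contains an inner letter and contains no cyclic shift of $c$ or $c^{-1}$. Then $\beta=c_vyc_{v'}^{-1}\in B$ is not in $\langle c'\rangle$, and its reduced word in the generators $z'$ contains neither $c'^2$ nor $c'^{-2}$.
\end{lem}

\begin{proof}
If $\beta\in\langle c'\rangle=\langle c\rangle$, then $y$ has the same value as a subword of $c^{\pm\infty}$. By \eqref{eq:unique} it is that subword, and so has no inner letter. This proves the first assertion.

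Lift the path to a path $\tilde y$ in the universal cover $\widetilde Y$. Let $\mathcal T$ be the Cayley tree of $B$ with respect to the $z'$. There is an equivariant map $\psi\colon\widetilde Y^{(1)}\to\mathcal T$ that collapses the lifts of the spanning tree and takes the inner edges bijectively to the edges of $\mathcal T$. The $4k$ inner edges of a polygon $\Phi$ map to a path reading $c'$, and every such path comes from exactly one polygon. The lift $\epsilon_\Phi$ of $\epsilon$ on $\Phi$ maps onto this same path, in reverse. The reduced form of $\psi(\tilde y)$ reads the reduced word of $\beta$.

We claim that \emph{if this reduced path contains the path of a polygon $\Phi$, in either direction, then $\tilde y$ traverses $\epsilon_\Phi$}.

Number the vertices of $\Phi$ by $0,\ldots,8k-1$, following the relator. Let $e_1$ and $e_3$ be its first and last inner edges. Let $e_2$ be an inner edge coming from pair number $\lceil k/2\rceil$. The endpoints of $e_1,e_2,e_3$ have numbers in
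\[
[0,5],\qquad[4k-8,4k+4],\qquad[8k-5,8k-4],
\]
respectively. In the Cayley graph of $\Gamma_h$, the endpoints of $e_1$ are thus within distance $10$ of those of $e_3$. By Theorem \ref{thm:BS}, they are at distance at least $4k-13>10$ from those of $e_2$. Consequently, a shortest path cannot visit endpoints of $e_1,e_2,e_3$ in this order or in the reverse order.

Each $e_i$ is an arc with both endpoints on the boundary of the simply connected surface $\widetilde Y$, so it separates $\widetilde Y$. Let $H_i$ be the closed side that does not contain $\Phi$. The three sets $H_i$ are disjoint. The only edges whose $\psi$-images traverse $\psi(e_i)$ are $e_i$, the edge $\epsilon_\Phi$, and the lift of $\epsilon$ on the other polygon adjacent to $e_i$. Apart from $\epsilon_\Phi$, these lie in $H_i$.

Since $\mathcal T$ is a tree, the first passages of $\psi(\tilde y)$ through $\psi(e_1),\psi(e_2),\psi(e_3)$ occur in the order in which these edges appear on its reduced form. If $\tilde y$ avoided $\epsilon_\Phi$, it would therefore visit $H_1,H_2,H_3$ in this order or its reverse. An edge path can enter or leave $H_i$ only at an endpoint of $e_i$. This contradicts the distance estimates and proves the claim.

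Finally, suppose that the reduced word of $\beta$ contains $c'^{\pm2}$. We obtain two polygons, and $\tilde y$ traverses the lift of $\epsilon$ on each. These two lifts lie on the same boundary line of $\widetilde Y$ and differ by one period of $c$. By \eqref{eq:unique}, the part of $y$ between their terminal vertices is $c$ or $c^{-1}$, contrary to the assumption.
\end{proof}

\subsection{Mapping to a free group}

\begin{proof}[Proof of Proposition \ref{prop:to free}]
Let $w$ be a shortest word for $\gamma$. A cyclic shift of $c(T)^{\pm1}$ determines $T$, and $w$ has fewer than $2^{k-1}$ subwords of length $4k$. We may therefore fix an admissible $T$ such that $w$ contains no cyclic shift of $c^{\pm1}$.

Let $A$ be the free group on the outer generators. Define an isomorphism $\tau\colon B\to A$ by sending the $j$-th pair $(a_i',b_i')$ to $(b_t,a_t)$, where $t$ is the $(k+1-j)$-th element of $T$. It takes basis letters to basis letters, and $\tau(c')=c^{-1}$. Hence
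\[
\rho|_A=\mathrm{id},\qquad\rho(\beta)=c^{9}\,\tau(\beta)\,c^{-9}\quad(\beta\in B)
\]
defines a homomorphism $\rho\colon\Gamma_h\to A$. An inner generator $z$ maps to $c_v^{-1}c^9\tau(z')c^{-9}c_v$, which has length at most $81k$. It remains to show that $\rho(\gamma)\ne1$. This is clear if $w$ has only outer letters, so assume it has an inner one.

Write $w=u_0y_1u_1\cdots y_ru_r$, where the $u_i$ are possibly empty words in outer letters, and each $y_i$ begins and ends with an inner letter and labels a path in $Y$. Such a decomposition exists, since every inner letter labels a loop in $Y$. Take $r$ minimal. Let the path of $y_i$ go from $v_i$ to $v_i'$, and put
\[
\beta_i=c_{v_i}y_ic_{v_i'}^{-1},\qquad
\alpha_0=u_0c_{v_1}^{-1},\qquad
\alpha_i=c_{v_i'}u_ic_{v_{i+1}}^{-1}\ \ (0<i<r),\qquad
\alpha_r=c_{v_r'}u_r.
\]
Then
\begin{equation}\label{eq:image}
\rho(\gamma)=\alpha_0\,c^9\,\tau(\beta_1)\,c^{-9}\,\alpha_1\cdots c^9\,\tau(\beta_r)\,c^{-9}\,\alpha_r.
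\end{equation}

By Lemma \ref{lem:winding}, $\tau(\beta_i)\notin\langle c\rangle$, and its reduced word does not contain $c^{\pm2}$. For $0<i<r$ we also have $\alpha_i\notin\langle c\rangle$. Otherwise $u_i$ would label a path along the boundary of $Y$ from $v_i'$ to $v_{i+1}$, and we could merge $y_iu_iy_{i+1}$, contrary to minimality. Furthermore, no $\alpha_i$ has $c^{\pm3}$ in its reduced word. Indeed, removing fewer than $|c|$ letters from each end of that word leaves a subword of $u_i$, and $u_i$ contains no cyclic shift of $c^{\pm1}$.

Consider the cancellation at one end of a displayed power $c^{\pm9}$ in \eqref{eq:image}. Fewer than $4|c|$ letters cancel against the adjacent factor $\alpha_i$ or $\tau(\beta_i)$. If that factor disappears entirely, the power may also cancel against the next power. The two powers run along translates of the axis of $c$ in the Cayley tree of $A$. These translates are distinct, because the factor between them is not in $\langle c\rangle$. They share at most one edge, since each two-letter word occurs at most once in the cyclic words $c$ and $c^{-1}$ together.

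So each power loses at most $4|c|+1$ letters at each end. As $2(4|c|+1)<9|c|$, part of every power survives, and $\rho(\gamma)\ne1$.
\end{proof}

\subsection{Passing to large genus}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
The group $\Gamma_g$ embeds in $\Gamma_2$. The embedding increases lengths by at most a constant factor, and intersecting a subgroup with $\Gamma_g$ does not increase its index. It is therefore enough to treat $g=2$.

Let $1\ne\gamma\in\Gamma_2$ have length at most $n$. Choose the least $k\ge6$ with $2^{k-1}>8kn$, so that $k=O(\log n)$, and put $N=2k-1$. Let $\Gamma'$ be the kernel of the map $\Gamma_2\to\mathbb{Z}/N\mathbb{Z}$ that sends $a_1$ to $1$ and the other generators to $0$. If $\gamma\notin\Gamma'$, we are done.

The Schreier generators of $\Gamma'$ are $t=a_1^N$ and
\[
x_i=a_1^ib_1a_1^{-i},\qquad y_i=a_1^ia_2a_1^{-i},\qquad z_i=a_1^ib_2a_1^{-i}\qquad(0\le i<N).
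\]
The relations are $x_{i+1}x_i^{-1}[y_i,z_i]=1$ for $0\le i<N$, where $x_N=tx_0t^{-1}$. Eliminating $x_1,\ldots,x_{N-1}$ leaves the single relation
\[
[t,x_0][y_0,z_0]\cdots[y_{N-1},z_{N-1}]=1.
\]
This identifies $\Gamma'$ with $\Gamma_{2k}$ in the presentation \eqref{eq:Gamma}. Each eliminated generator has length at most $4N+1<8k$ in the remaining ones. So an element $\gamma\in\Gamma'$ as above has length at most $8kn<2^{k-1}$ in $\Gamma_{2k}$.

Proposition \ref{prop:to free} maps $\gamma$ to a non-trivial element of length $O(k^2n)$ in a free group. Apply Theorem \ref{thm:free}, whose constant does not depend on the rank, and pull the resulting subgroup back to $\Gamma'$. It omits $\gamma$, and its index in $\Gamma_2$ is
\[
O\!\left(N\,(k^2n)^{6/7}\log(k^2n)\right)=O\!\left(n^{6/7}\log^4n\right).\qedhere
\]
\end{proof}

\section{Epilogue}

Our results rule out linear growth of $D_{\F}$ and $D_{\Gamma_g}$, and laws of linear length for $S_d$. They do not determine the true orders of growth, and we have no reason to expect the exponent $6/7$ to be sharp. One visible loss is the term $\ell^2$ in Proposition \ref{prop:shared}, which comes from requiring each route to be embedded in the core. By Proposition \ref{prop:to free}, any better exponent for free groups would pass to surface groups, at the cost of powers of $\log n$. We do not know whether the length of the shortest law of $S_d$ grows faster than every polynomial.

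\end{document}
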